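\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{\varepsilon}
\begin{document}
\title[Sharp Sobolev exponent]{The sharp Sobolev exponent in the inverse boundary value problem for the conductivity equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge3$ we construct two different scalar conductivities, bounded above and below, which belong to $W^{1,p}$ for all $p<2$ and have the same Dirichlet-to-Neumann map on the whole boundary. Together with the uniqueness theorem of \cite{CJLT2} for $W^{1,2}$, this shows that $p=2$ is the exact threshold.
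\end{abstract}
\maketitle

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded Lipschitz domain with unit outer normal $\nu$. By a \emph{conductivity} we mean a real measurable function $\gamma$ which is bounded above and below by positive constants. We study the equation
\begin{equation}\label{eq}
\dv(\gamma\nabla u)=0\quad\mbox{in }\Omega
\end{equation}
and its full Cauchy data
$$
\mathcal C_\gamma=\left\{(u,\gamma\partial_\nu u)\vert_{\partial\Omega};\ u\in H^1(\Omega)\mbox{ solves }(\ref{eq})\right\}.
$$
This set is the graph of the Dirichlet-to-Neumann map. Calder\'on \cite{C} asked whether it determines $\gamma$. We are concerned with the least regularity under which it does.

In the plane no regularity is needed, by the theorem of Astala and P\"aiv\"arinta \cite{AP}. For the planar Schr\"odinger equation, following Bukhgeim \cite{Bu}, uniqueness for $L^p$ potentials was obtained by Imanuvilov and Yamamoto \cite{IY} for $p>2$ and by Bl\aa sten, Tzou and Wang \cite{BTW} for $p>4/3$. C\^arstea and Wang \cite{CW} and Feizmohammadi \cite{F} have now covered all $p>1$.

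For $n\ge3$, the theorem of Sylvester and Uhlmann \cite{SU} was extended to $C^1$ conductivities by Haberman and Tataru \cite{HT} and to Lipschitz ones by Caro and Rogers \cite{CR}. The class $W^{1,n}$ was reached by Haberman \cite{H} for $n=3,4$ and by Chen, Jiang, Liu and Tao \cite{CJLT1} in higher dimensions. Very recently the same four authors proved that in every dimension $n\ge 3$ two conductivities in $W^{1,2}(\Omega)$ with the same Cauchy data coincide \cite[Theorem 1.4]{CJLT2}.

In the opposite direction, the preprint \cite{O} shows that uniqueness fails for bounded measurable conductivities in dimension three. In \cite[Theorem 1.2]{CJLT2} counterexamples are given in $W^{s,p}$ for $0<s<1$ and $sp<1/2$, $n\ge3$. As far as we know, no counterexample with even one integrable derivative has been published, so the range $1\le p<2$ in the scale $W^{1,p}$ has remained open. We settle it.

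\begin{theorem}\label{main}
Let $n\ge3$. There exist conductivities $\gamma_1\ne\gamma_2$, equal to $1$ outside a compact subset of $\Omega$, such that
$$
\gamma_1,\gamma_2\in\bigcap_{1\le p<2}W^{1,p}(\Omega)\quad\mbox{and}\quad \mathcal C_{\gamma_1}=\mathcal C_{\gamma_2}.
$$
\end{theorem}

Combining this with \cite[Theorem 1.4]{CJLT2}, which is not used anywhere else below, we obtain

\begin{corollary}
Let $n\ge3$ and $1\le p\le\infty$. The map $\gamma\mapsto\mathcal C_\gamma$ is injective on the set of conductivities in $W^{1,p}(\Omega)$ if and only if $p\ge2$.
\end{corollary}

Since $\gamma_j$ is bounded, $\Vert\gamma_j(\cdot+h)-\gamma_j\Vert_{L^q}^q\le C\vert h\vert^p$ whenever $1\le p\le q<\infty$ and $p<2$. Hence the same pair lies in $W^{s,q}$ for all $0<s<1$ with $sq<2$, which enlarges the range $sq<1/2$ of \cite{CJLT2}. We make no claim about continuous conductivities.

We construct a conductivity all of whose solutions are constant on a Cantor set of positive capacity. Then we multiply it by the square of a potential generated on that set. We claim no novelty for this general scheme. Its antecedents are \cite{O} and the self-similar construction in \cite{CJLT2}, and Daud\'e, Kamran and Nicoleau \cite{DKN} used such a multiplication together with the failure of unique continuation for partial data.

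The difficulty is to make a solution vanish across a closed surface with a coefficient in $W^{1,p}$. As in the examples of Pli\'s \cite{P} and Miller \cite{M}, we pass through solutions of increasing frequency $k$. Changing the coefficient by a fixed amount in a whole layer of thickness $1/k$ would contribute $k^{p-1}$ to $\int\vert\nabla\gamma\vert^p$, which is too much even for $p=1$. We change it only along a few segments, which contributes $k^{p-n+1}$ up to logarithms. The segments carry active sources, and each source is replaced by a passive conductor which draws its energy from a nearby place where the solution is larger. This replacement is Proposition \ref{real}. Its proof uses the functional of Kohn and Vogelius \cite{KV}, thin wires as in Camar-Eddine and Seppecher \cite{CS}, and successive corrections in the spirit of Wolff \cite{W}.

\medskip
{\bf Notations.} Solutions are real weak solutions in $H^1_{loc}$. We write $e_1,\dots,e_n$ for the standard basis, $B(x,r)$ for an open ball, and $\langle v\rangle_B$ for the mean of $v$ over $B$. The constants $C,c>0$ may change from line to line. If $D$ is a bounded connected open set with smooth boundary, we put $D^s=\{x;\ \dist(x,D)<s\}$. A function $\theta$, harmonic near $\partial D$, is called \emph{passive} on $\partial D$ if
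\begin{equation}\label{pass}
\int_{\partial D}\Phi(\theta)\,\partial_\nu\theta\,dS\ge0\quad\mbox{for all nondecreasing }\Phi\in C^1(\R).
\end{equation}
Taking $\Phi=\pm1$, we see that its total flux is zero.

\medskip
Solutions of conductivity equations in $D$ satisfy (\ref{pass}). We begin with a converse.

\begin{proposition}\label{real}
Let $\ve\in(0,1)$ be so small that $O=\{x;\ \dist(x,\partial D)<3\ve\}$ is a tubular neighborhood of $\partial D$. Let $\mathcal F$ be a set of harmonic functions in $O$ which is compact under locally uniform convergence. Suppose that every $\theta\in\mathcal F$ is passive on $\partial D$ and is not constant on any component of $O$. Then there is $K>0$ with the following property. For every $\theta\in\mathcal F$ there are a conductivity $\gamma$ and a solution $u\in H^1(D^{2\ve})$ of $\dv(\gamma\nabla u)=0$ such that
$$
K^{-1}\le\gamma\le K,\quad\Vert\gamma\Vert_{H^1(D^{2\ve})}\le K,\qquad
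\gamma=1,\ \ \nabla u=\nabla\theta\ \mbox{ in }D^{2\ve}\setminus\overline{D^\ve}.
$$
\end{proposition}

{\bf Proof.} Put $N_0=D^{2\ve}\setminus\overline D$ and $N_s=D^{2\ve}\setminus\overline{D^s}$. For a conductivity $\gamma$ in $D^{2\ve}$, let $u_\gamma$ solve the Neumann problem with data $\partial_\nu\theta$ on $\partial D^{2\ve}$.

{\bf Step 1.} \emph{For every $\theta\in\mathcal F$ and $\delta>0$ there is a conductivity with $\gamma-1\in C_0^\infty(D)$ and $\Vert\nabla(u_\gamma-\theta)\Vert_{L^2(N_0)}<\delta$.}

Let $g=\partial_\nu\theta\vert_{\partial D}$. Suppose that $u$ is Lipschitz in $\overline D$, $u=\theta$ on $\partial D$, and $J\in L^2(D)^n$ satisfies
\begin{equation}\label{cur}
\int_DJ\cdot\nabla v\,dx=\int_{\partial D}gv\,dS\quad\forall v\in H^1(D).
\end{equation}
Extend $u$ and $J$ to $N_0$ by $\theta$ and $\nabla\theta$. If $\gamma=1$ in $N_0$, then testing with $u_\gamma-u$ gives
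$$
\Vert\nabla(u_\gamma-\theta)\Vert^2_{L^2(N_0)}\le\int_D\gamma^{-1}\vert J-\gamma\nabla u\vert^2dx.
$$
Take for $\gamma$ the truncation of $\vert J\vert/\vert\nabla u\vert$ to $[1/T,T]$, with $0/0=1$. As $T\to\infty$, the right side tends to $2\int_D\vert J\vert\vert\nabla u\vert dx-2\int_{\partial D}g\theta\,dS$. For fixed $T$, dominated convergence allows us to replace $\gamma$ by a function with $\gamma-1\in C_0^\infty(D)$. So it suffices to find pairs $(u,J)$ with
\begin{equation}\label{goal}
\int_D\vert J\vert\vert\nabla u\vert dx\le\int_{\partial D}g\theta\,dS+o(1).
\end{equation}

By (\ref{pass}), the images of $g_+dS$ and $g_-dS$ under $\theta$ have equal mass, and the first stochastically dominates the second. The monotone coupling of these images lifts to a positive measure $\pi$ on $\partial D\times\partial D$ with marginals $g_+dS$ and $g_-dS$, concentrated on $\{\theta(x)\ge\theta(y)\}$.

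For small $\eta>0$ take a maximal $\eta$-separated set $\{x_a\}\subset\partial D$ and a partition of unity $\{\phi_a\}$ on $\partial D$ with $\phi_a$ supported in $B(x_a,2\eta)$. Put
$$
B_a=B(x_a-\eta\nu(x_a),\eta/10),\quad\theta_a=\theta(x_a),\quad I_{ab}=\iint\phi_a(x)\phi_b(y)\,d\pi.
$$
Then
\begin{equation}\label{Iab}
\int_{\partial D}g\phi_a\,dS=\sum_b(I_{ab}-I_{ba}),\qquad\sum_{a,b}I_{ab}\vert\theta_a-\theta_b\vert\le\int_{\partial D}g\theta\,dS+C\eta.
\end{equation}
By the trace and Poincar\'e inequalities, the functional $\int g\phi_a(v-\langle v\rangle_{B_a})dS$ is represented by a vector field in $D\cap B(x_a,3\eta)$ of $L^2$ norm at most $C\eta^{n/2}$. Summing over $a$, we get $J_0\in L^2(D)^n$ with
$$
\Vert J_0\Vert_{L^1}\le C\eta,\qquad\int_DJ_0\cdot\nabla v\,dx=\sum_a\int_{\partial D}g\phi_a(v-\langle v\rangle_{B_a})\,dS.
$$
Let $u_0$ be an extension of $\theta\vert_{\partial D}$ which equals $\theta_a$ on $B_a$ and has Lipschitz constant independent of $\eta$.

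For $a\ne b$ join a point of $B_b$ to a point of $B_a$ by a simple polygonal arc in $D$. We require that it meet $\bigcup_c\overline{B_c}$ only in an initial and a final segment. Since $n\ge3$, the arcs can be chosen pairwise disjoint. Convolve $I_{ab}$ times the tangent vector measure of the arc with a nonnegative mollifier supported in $B(0,\varrho)$. After adding $L^2$ fields supported in $\overline{B_a}$ and $\overline{B_b}$, we obtain $J_{ab}$ with
$$
\int_DJ_{ab}\cdot\nabla v\,dx=I_{ab}(\langle v\rangle_{B_a}-\langle v\rangle_{B_b}).
$$
By (\ref{Iab}), the field $J=J_0+\sum J_{ab}$ satisfies (\ref{cur}).

On each arc select a straight piece away from the vertices and the balls. In the $\varrho$-neighborhood of the arc, replace $u_0$ by the function which equals $\theta_b$ before this piece, equals $\theta_a$ after it, and is affine in the axial variable along it. Join this function to $u_0$ by a cutoff in the $2\varrho$-neighborhood, and call the result $u$. It is still constant on each $B_a$, and $\int\vert J_{ab}\vert\vert\nabla u\vert dx=I_{ab}\vert\theta_a-\theta_b\vert$. In the union $S_\varrho$ of the $2\varrho$-neighborhoods we have $\vert\nabla u\vert\le C_\eta/\varrho$, so
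$$
\int_D\vert J_0\vert\vert\nabla u\vert dx\le C\eta+C_\eta\varrho^{(n-3)/2}\Vert J_0\Vert_{L^2(S_\varrho)}.
$$
Letting $\varrho\to0$ and then $\eta\to0$, we obtain (\ref{goal}).

{\bf Step 2.} We prepare two facts. First, there is $\beta\in(0,1]$ such that
\begin{equation}\label{sub}
\operatorname{mes}\{x\in N_0;\ \vert\nabla\theta(x)\vert\le\tau\}\le C\tau^\beta\quad\forall\theta\in\mathcal F,\ \tau>0.
\end{equation}
Indeed, by analyticity, near any point of $\mathcal F\times\overline{N_0}$ some directional derivative, of some order $q\ge0$, of a component of $\nabla\theta$ is bounded away from zero. For $q\ge1$, a function $f$ on an interval with $\vert f^{(q)}\vert\ge1$ satisfies $\operatorname{mes}\{\vert f\vert\le\tau\}\le C_q\tau^{1/q}$ (see \cite{CCW}). Fubini's theorem and a finite covering give (\ref{sub}).

Second, let $\omega$ be a smooth conductivity equal to $1$ outside $B(0,1)$. For $E\in\R^n$ let $\psi$ be the decaying solution of $\dv(\omega(E+\nabla\psi))=0$. It has zero flux, so $\psi=O(\vert x\vert^{1-n})$ and $\nabla\psi=O(\vert x\vert^{-n})$. Define the matrix $P_\omega$ by $P_\omega E=\int(\omega-1)(E+\nabla\psi)dx$. We claim that there are $\omega_1,\dots,\omega_L$ such that the vectors $p_l=P_{\omega_l}e_1$ generate $\R^n$ as a convex cone.

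For $\omega=1+s\varphi$ the Neumann series gives
$$
P_\omega=s\Big(\int\varphi\,dx\Big)I-\frac{s^2}{(2\pi)^n}\int\frac{\xi\xi^T}{\vert\xi\vert^2}\vert\widehat\varphi\vert^2d\xi+O(s^3).
$$
Take $\varphi\ge0$ so strongly compressed in one direction that the second matrix is not scalar. Small $s$ of the two signs then give non-scalar matrices $P_\pm$ with traces of opposite signs. An orthogonal change of variables replaces $P_\pm$ by $RP_\pm R^T$. Suppose that $X\cdot RP_\pm R^Te_1\le0$ for all $R\in O(n)$. Averaging in $R$ gives $X\cdot e_1=0$, and then all these scalar products vanish. Some vector $RP_+R^Te_1$ is not parallel to $e_1$, and its images under the orthogonal maps fixing $e_1$ are of the same form. Hence $X=0$, and the claim follows.

{\bf Step 3.} \emph{There are $C_0,K_0$, depending only on $D,\ve,\mathcal F$, with the following property. Let $0\le s<s+\sigma\le\ve$ and $0<\delta\le C_0^{-1}\sigma^{C_0}$. Let $\gamma$ be any conductivity with $\gamma=1$ in $N_s$ and $\Vert\nabla(u_\gamma-\theta)\Vert_{L^2(N_s)}\le\delta$. Then there is $\gamma'$ with $\gamma'-\gamma\in C_0^\infty(N_s\setminus\overline{N_{s+\sigma}})$, $K_0^{-1}\le\gamma'\le K_0$ in $N_s$, and}
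\begin{equation}\label{step}
\Vert\nabla(u_{\gamma'}-\theta)\Vert_{L^2(N_{s+\sigma})}\le\delta^{1+\beta/32},\qquad\Vert\gamma'-\gamma\Vert_{H^1}\le\delta^{1/64}.
\end{equation}

In this step $\lesssim$ means an inequality up to a factor $C\sigma^{-C}$. Let $d=\dist(\cdot,D)$ and $\mathcal L=\{s+\sigma/3<d<s+2\sigma/3\}$. Let $e$ be $u_\gamma-\theta$ minus its mean on each component of $N_s$. This function is harmonic and has zero Neumann data on $\partial D^{2\ve}$. So its flux through every component of every level surface of $d$ is zero, and on these surfaces we can solve $\Delta_Tf=\partial_de$, where $T$ refers to tangential operators.

Let $\chi=\chi(d)$ increase from $0$ to $1$ on $[s+2\sigma/5,s+3\sigma/5]$. Put $F=\chi'(d)(e\nabla d+\nabla_Tf)$ and $\widetilde u=u_\gamma-\chi e$. Then $\int\nabla(\chi e)\cdot\nabla v\,dx=\int F\cdot\nabla v\,dx$ for all $v\in H^1(D^{2\ve})$, and $\nabla\widetilde u=\nabla\theta$ in $N_{s+\sigma}$. By interior estimates,
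$$
\vert F\vert+\vert\nabla\widetilde u-\nabla\theta\vert\lesssim\delta\quad\mbox{in }\mathcal L.
$$

Set $h=\delta^{1/8}$, $\tau=\delta^{1/16}$ and $\mu=\delta/\tau$. Consider the cubes $Q$ of a grid of side $h$ which meet the support of $F$. They lie in $\mathcal L$. Let $x_Q$ be the center of $Q$ and $E_Q=\nabla\theta(x_Q)$. Call $Q$ good if $\vert E_Q\vert\ge\tau$. By (\ref{sub}) the other cubes have total measure at most $C\tau^\beta$. For good $Q$ choose $R_Q\in O(n)$ with $E_Q=\vert E_Q\vert R_Qe_1$, and write
\begin{equation}\label{match}
\int_QF\,dx=\sum_{l=1}^Lr_{Q,l}^n\vert E_Q\vert R_Qp_l,\qquad 0\le r_{Q,l}^n\lesssim\mu h^n.
\end{equation}
Take $L$ disjoint balls $B(z_{Q,l},ch)$ in $Q$. In each of them put $\gamma'=\omega_l(R_Q^{-1}(x-z_{Q,l})/r_{Q,l})$, or $\gamma'=1$ if $r_{Q,l}=0$. Put $\gamma'=\gamma$ elsewhere. For large $C_0$ we have $r_{Q,l}<ch/4$. The set $\mathcal A=\{\gamma'\ne\gamma\}$ has measure $\lesssim\mu$, and
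$$
\Vert\nabla(\gamma'-\gamma)\Vert_{L^2}^2\le C\sum r_{Q,l}^{n-2}\lesssim h^{-2}\mu^{1-2/n}\le\delta^{1/16}.
$$
This gives the second inequality in (\ref{step}).

Let $X$ be a vector field of unit $L^2$ norm, vanishing outside $N_{s+\sigma}$. Let $v$ solve $\int\gamma\nabla v\cdot\nabla\varphi\,dx=\int X\cdot\nabla\varphi\,dx$ for all $\varphi\in H^1(D^{2\ve})$, and define $v'$ in the same way with $\gamma'$. Energy estimates and the harmonicity of $v$ near $\overline{\mathcal L}$ give
\begin{equation}\label{vv}
\Vert\nabla v\Vert_{C^1(\mathcal L)}\lesssim1,\qquad\Vert\nabla(v'-v)\Vert_{L^2(N_s)}\lesssim\mu^{1/2},\qquad\int_{\mathcal A}\vert\nabla v'\vert dx\lesssim\mu.
\end{equation}
These constants do not depend on the values of $\gamma$ outside $N_s$. The equations for $u_{\gamma'}$ and $\widetilde u$ imply
\begin{equation}\label{dual}
\int X\cdot\nabla(u_{\gamma'}-\theta)dx=\int F\cdot\nabla v'dx-\int(\gamma'-\gamma)\nabla\widetilde u\cdot\nabla v'dx.
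\end{equation}
By (\ref{vv}), the first integral on the right equals
\begin{equation}\label{sum}
\sum_{Q\ \mathrm{good}}\Big(\int_QF\,dx\Big)\cdot\nabla v(x_Q)
\end{equation}
with an error $\lesssim\delta(\mu^{1/2}+h+\tau^\beta)$. In the second integral we may replace $\nabla\widetilde u$ by $E_Q$ in each cube, with an error $\lesssim\mu(h+\delta)$.

Fix one ball $B=B(z_{Q,l},ch)$. Let $\psi$ be the decaying function of Step 2 for the rescaled inclusion in $B$ and the vector $E_Q$. Let $\zeta\in C_0^\infty(B)$ equal $1$ on the concentric half ball, with $\vert\nabla\zeta\vert\le C/h$, and put
$$
\mathcal I(\varphi)=\int_B(\psi\nabla\varphi-\varphi\nabla\psi)\cdot\nabla\zeta\,dx.
$$
Test the equation for $\psi$ with $\zeta v'$ and $\zeta v$, and the equations for $v'$ and $v$ with $\zeta\psi$. This gives
$$
\mathcal I(v')=\int_B(\gamma'-1)E_Q\cdot\nabla v'dx,\qquad\mathcal I(v)=\int_B(\gamma'-1)(E_Q+\nabla\psi)\cdot\nabla v\,dx.
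$$
The last integral equals $r_{Q,l}^n\vert E_Q\vert R_Qp_l\cdot\nabla v(x_Q)$ with an error $\lesssim r_{Q,l}^nh$. Moreover $\mathcal I(1)=0$, so the decay of $\psi$ and Poincar\'e's inequality yield
$$
\vert\mathcal I(v'-v)\vert\le C(r_{Q,l}/h)^n\int_B\vert\nabla(v'-v)\vert dx.
$$
Summing over the balls and using (\ref{match}), we find that the second integral in (\ref{dual}) also equals (\ref{sum}), with an error $\lesssim\mu(h+\delta)+\mu^{3/2}$. Thus (\ref{dual}) is $\lesssim\delta^{1+\beta/16}$ in absolute value. This proves (\ref{step}) for large $C_0$.

{\bf Step 4.} Put $\sigma_i=2^{-i-1}\ve$ and $\delta_{i+1}=\delta_i^{1+\beta/32}$. Fix $\delta_0$ so small that $\delta_i\le C_0^{-1}\sigma_i^{C_0}$ for all $i\ge0$ and $\sum\delta_i^{1/64}\le1$. The conductivity which Step 1 gives for $\theta$ and $\delta_0$ also serves for all nearby elements of $\mathcal F$. So finitely many smooth conductivities serve for all of $\mathcal F$.

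Starting from one of them, apply Step 3 with $\sigma_i,\delta_i$ for $i=0,1,\dots$. The modifications lie in disjoint layers inside $D^\ve$. The conductivities have common upper and lower bounds, and converge in $H^1$ to some $\gamma$. The gradients of the Neumann solutions therefore converge in $L^2$, and $\nabla u_\gamma=\nabla\theta$ in $N_\ve$. $\blacksquare$

\medskip
Next we construct a harmonic function with few singularities which decays rapidly towards a closed surface. Let $M$ be a compact convex body with smooth boundary $\Sigma$ and outer normal $\nu_y$, $y\in\Sigma$. Put $t(x)=\dist(x,M)$ and $\Sigma_\tau=\{t=\tau\}$. By convexity, for $y,y'\in\Sigma$ and $s,s'\ge0$,
\begin{equation}\label{conv}
\begin{gathered}
t(y+s\nu_y)=s,\qquad\vert y+s\nu_y-y'-s'\nu_{y'}\vert\ge\vert y-y'\vert,\\
\vert y+s\nu_y-y'\vert^2\ge s^2+\vert y-y'\vert^2.
\end{gathered}
\end{equation}
For $y\in\Sigma$ fix $R_y\in O(n)$ with $R_ye_n=\nu_y$.

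Let $j_0$ be a large integer. Below, $o(1)$ refers to $j_0\to\infty$, uniformly in $j\ge j_0$. Set
$$
k_j=2^j,\quad\ell_j=j^{-2},\quad\Lambda_j=k_j\ell_j,\quad h_j=\frac1{20k_j},\quad t_{j_0}=1,\quad t_{j+1}=t_j+120\ell_j.
$$
Then $t_\infty=\lim t_j=1+o(1)$. We omit the index $j$ of $k,\ell,\Lambda,h$ when it is fixed. Choose increasing sets $Y_j\subset\Sigma$ such that $Y_j$ is a maximal $j^{-8}$-separated set. It has at most $Cj^{8n}$ points. The points
$$
x_{y,m}=y+(t_j+mh)\nu_y,\qquad y\in Y_j,\quad m\in\mathbb Z,\quad\vert m\vert h\le40\ell,
$$
are called the \emph{sites} of level $j$.

Put $a_j(t)=A_j(t_j/t)^{k+n-2}$, where $A_{j_0}=1$ and $A_{j+1}$ is determined by $a_{j+1}(t_j)=A_j$. Thus
\begin{equation}\label{Aj}
A_{j+1}=A_je^{-(240+o(1))\Lambda}.
\end{equation}
The function
$$
H_j(x)=A_jt_j^{k+n-2}\sum_{y\in Y_j}\operatorname{Im}\frac{\big((x-y)\cdot(\nu_y+iR_ye_1)\big)^k}{\vert x-y\vert^{2k+n-2}}
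$$
is a sum of Kelvin transforms of harmonic polynomials. It is harmonic outside $M$, and $\vert H_j(x)\vert\le Cj^{8n}a_j(t(x))$. For $y\in Y_j$, $t=1+o(1)$ and $\xi$ in a fixed bounded set,
\begin{equation}\label{plane}
H_j(y+t\nu_y+R_y\xi/k)=a_j(t)\big(e^{-\xi_n}\sin\xi_1+o(1)\big).
\end{equation}
Indeed, the term indexed by $y$ has this form. By (\ref{conv}), every other term is at most $Ca_j(t)\exp(-ckj^{-16})$.

Further, let
$$
b(t)=A_j\exp\Big(\Lambda\phi\Big(\frac{t-t_j}\ell\Big)\Big),\quad\phi(s)=\frac14-s-\frac{s^2}4,\quad\epsilon_j=A_je^{-300\Lambda},
$$
and $\widetilde b=\max(b,\epsilon_j)$. Since $\phi(s)=5/4-(s+2)^2/4$, the function $\log\widetilde b$ is $18k$-Lipschitz, and $\widetilde b(t)=\epsilon_j$ for $\vert t-t_j\vert\ge40\ell$. With $\Gamma(\xi)=\xi_1\vert\xi\vert^{-n}$, we place an alternating chain of dipoles on each normal:
$$
w_y(x)=\sum_{\vert m\vert h\le40\ell}(-1)^mb(t_j+mh)\,\Gamma\big(R_y^{-1}(x-x_{y,m})/h\big),\qquad W_j=\sum_{y\in Y_j}w_y.
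$$

\begin{proposition}\label{needle}
Suppose that $x$ is at distance at least $h/8$ from the poles of $w_y$. Let $s=(x-y)\cdot\nu_y$, and let $\rho$ be the distance from $x$ to the line $y+\R\nu_y$. Then
\begin{equation}\label{w1}
\vert w_y(x)\vert\le C\big(\widetilde b(s)e^{-\rho/h}+\epsilon_j\big).
\end{equation}
Consequently $\vert w_y(x)\vert\le C\epsilon_j$ if $s<0$, and in all cases
\begin{equation}\label{w2}
\vert w_y(x)\vert\le C\big(\widetilde b(t(x))e^{-2k\rho}+\epsilon_j\big).
\end{equation}
\end{proposition}

{\bf Proof.} Write $x=y+t_j\nu_y+hR_y\xi$ and $r=\rho/h$. The $m$-th term of $w_y$ is $(-1)^mf(m)$, where
$$
f(z)=g(z)\,\xi_1\big(r^2+(z-\xi_n)^2\big)^{-n/2},\qquad g(z)=A_j\exp\Big(\frac\Lambda4-\frac z{20}-\frac{z^2}{1600\Lambda}\Big).
$$
The function $f$ is holomorphic off the two rays $\operatorname{Re}z=\xi_n$, $\vert\operatorname{Im}z\vert\ge r$. Since $\phi(\pm40)<-359$, the sum of $g(m)$ over $\vert m\vert h>40\ell$ is at most $\epsilon_j$. For $z=u+iv$ with $\vert v\vert\le V=200\Lambda$ and $\dist(z,\mathbb Z)\ge1/4$, we have
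\begin{equation}\label{sin}
\vert g(z)/\sin\pi z\vert\le Cg(u)e^{-2\vert v\vert},\qquad g(u)\le\widetilde b(s)e^{\vert u-\xi_n\vert}.
\end{equation}

Let $r\ge1$. Extending the sum to all $m\in\mathbb Z$ changes it by at most $\epsilon_j$. By the residue theorem, the full sum is the integral of $f(z)/(2i\sin\pi z)$ over the two curves
$$
\vert v\vert=\min(r/2+\vert u-\xi_n\vert,V).
$$
On these curves $\vert r^2+(z-\xi_n)^2\vert\ge cr^2$, so $\vert f\vert\le C\vert g\vert$. By (\ref{sin}), the slanted parts contribute at most $C\widetilde b(s)e^{-r}$. The horizontal parts contribute at most $Ce^{-400\Lambda}\int g(u)du\le\epsilon_j$.

Let $r<1$, and let $m_1$ be an integer nearest to $\xi_n$. The terms with $\vert m-m_1\vert\le2$ which occur in $w_y$ are bounded by $C\widetilde b(s)$. For the remaining terms we argue as above, with the curves $\vert v\vert=\min(\vert u-m_1\vert-5/2,V)$, $\vert u-m_1\vert\ge5/2$. This proves (\ref{w1}).

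If $s<0$, then $\widetilde b(s)=\epsilon_j$. If $s\ge0$, then $\vert t(x)-s\vert\le\rho$ by (\ref{conv}), so $\widetilde b(s)\le\widetilde b(t(x))e^{18k\rho}$. Since $1/h=20k$, we obtain (\ref{w2}). $\blacksquare$

\medskip
By a \emph{multipole} at $z$ we mean a finite linear combination of derivatives of $\vert x-z\vert^{2-n}$ of order at least one. Its flux around $z$ is zero. The next proposition shows that multipoles at the sites approximate any exterior field very accurately, with a loss which is only $e^{o(\Lambda)}$.

\begin{proposition}\label{runge}
Let $V$ be harmonic in $\{t>t_j-h\}$, with $\vert V\vert\le A$ there and $V=O(\vert x\vert^{1-n})$ at infinity. Then there is a sum $P$ of multipoles at the sites of level $j$ such that
$$
\vert P-V\vert\le Ae^{-k}\quad\mbox{for }t\ge t_j+j^{-3},
$$
and $\vert P(x)\vert\le Ae^{Ck/j^3}$ whenever $x$ is at distance at least $h/8$ from these sites.
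\end{proposition}

{\bf Proof.} Let $N=\lceil k/j^4\rceil$, and let $d\in[j^{-7}/2,j^{-7}]$ be a multiple of $h$. Put $\tau=t_j$ and $G(x)=\vert x\vert^{2-n}$. On $\Sigma_\tau$ we have $\vert\nabla V\vert\le CkA$. Moreover $\partial_\nu V$ has mean zero there, so it is the tangential divergence of a field of $L^2$ norm at most $CkA$. Green's formula and an integration by parts on $\Sigma_\tau$ give
$$
V(x)=\int_{\Sigma_\tau}\nabla G(x-z)\cdot F(z)\,dS_z\quad(t(x)>\tau),\qquad\Vert F\Vert_{L^1}\le CkA.
$$
Divide $\Sigma_\tau$ into pieces, each lying within $Cj^{-8}$ of a site on $\Sigma_\tau$. On each piece, replace $\nabla G(x-z)$ by its Taylor polynomial in $z$ of degree $N$ about that site. The result is a sum $P'$ of multipoles.

If $x$ is at distance $r$ from the site, the Taylor term of degree $l$ is at most $Cr^{1-n}(Cj^{-8}/r)^l$. Hence
$$
\vert P'-V\vert\le k^C(C/j)^NA\le Ae^{-N}\quad\mbox{for }t\ge\tau+d/2.
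$$
At distance at least $h/8$ from the sites we have $\vert P'\vert\le k^C(Ck)^NA\le Ae^{Ck/j^3}$.

Now repeat the construction with $V-P'$ and $\tau+d$ in place of $V$ and $\tau$, and so on, $j^4$ times in all. The sum of the multipoles obtained has the stated properties. $\blacksquare$

\begin{proposition}\label{shield}
There are a conductivity $\gamma^*$ in $\R^n$ and a solution $u^*$ of $\dv(\gamma^*\nabla u^*)=0$ in $\{t>0\}$ with the following properties. We have $\gamma^*=1$ outside $\{3/4<t<2\}$, and $\gamma^*-1\in W^{1,p}(\R^n)$ for all $p<2$. The function $u^*$ vanishes for $t\ge2$ and is not constant near $\Sigma_{1/2}$.
\end{proposition}

{\bf Proof. Step 1: a function with point singularities.} Put $U_{j_0}=H_{j_0}$. Suppose that $U_j$ is harmonic for $t\ge t_j-60\ell_{j-1}$, is $O(\vert x\vert^{1-n})$ at infinity, and satisfies
\begin{equation}\label{ind}
\vert U_j-H_j\vert\le A_j\quad\mbox{for }t\ge t_j-60\ell_{j-1}.
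\end{equation}
Apply Proposition \ref{runge} to $V=H_{j+1}-U_j$ with $A=Cj^{8n}A_j$. We obtain $P_j$ such that
\begin{equation}\label{Pj}
\vert U_j+P_j-H_{j+1}\vert\le\epsilon_j\ \mbox{ for }t\ge t_j+j^{-3},\qquad\vert P_j\vert\le A_je^{o(\Lambda)}.
\end{equation}
The last bound holds at distance at least $h/8$ from the sites. Set $U_{j+1}=U_j+P_j+W_j$. By (\ref{w2}), $\vert W_j\vert\le Cj^{8n}\epsilon_j$ for $\vert t-t_j\vert\ge60\ell$. In view of (\ref{Aj}), this gives (\ref{ind}) for $j+1$.

For $t\le t_j+60\ell$ the same bounds give
\begin{equation}\label{tail}
\sum_{i>j}(\vert P_i\vert+\vert W_i\vert)\le\sum_{i>j}A_ie^{\Lambda_i}\le A_je^{-230\Lambda}.
\end{equation}
So $\theta=\lim U_j$ exists and is harmonic in $\{0<t<t_\infty\}$, except at the sites. Its flux around each site is zero.

Consider the layer $Z_j=\{t_j-60\ell_{j-1}\le t\le t_j+60\ell_j\}$. In it, put $(H,a)=(H_j,a_j)$ for $t\le t_j$ and $(H,a)=(H_{j+1},a_{j+1})$ for $t>t_j$. Let $E(t)=\max(a(t),b(t))$. With $s=(t-t_j)/\ell$, we have
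$$
\log(a/A_j)=-\Lambda\big(\max(s,2s)+o(1)\big).
$$
Thus $b\ge a$ only for $-1-o(1)\le s\le2+\sqrt5+o(1)$. It follows that
\begin{equation}\label{E}
-4k\le(\log E)'\le-k/3,\qquad E\ge A_je^{-121\Lambda}\quad\mbox{in }Z_j.
\end{equation}
Also $E\ge A_je^{(1/4-o(1))\Lambda}$ for $t\le t_j+j^{-3}$. We use (\ref{ind})--(\ref{tail}) separately for $t\le t_j+j^{-3}$ and for $t\ge t_j+j^{-3}$, and note that $\vert H_j\vert+\vert H_{j+1}\vert\le Cj^{8n}A_j$ for $t\ge t_j$. We obtain
\begin{equation}\label{dec}
\vert\theta-W_j-H\vert\le e^{-\Lambda/5}E(t)
\end{equation}
at all points of $Z_j$ at distance at least $h/8$ from the sites.

{\bf Step 2: the behavior near a chain.} For $y\in Y_j$ and $\vert m\vert h\le41\ell$, define $x_{y,m}$ by the same formula as before. Put
$$
E_m=E(t_j+mh),\qquad\theta_m(\xi)=\theta(x_{y,m}+hR_y\xi).
$$
Let $\alpha$ and $\beta$ be the values of $a/E$ and $b/E$ at $t_j+mh$, so that $\max(\alpha,\beta)=1$. Let $\xi$ range over a fixed bounded set, at distance at least $1/8$ from $\mathbb Ze_n$. By (\ref{conv}) and Proposition \ref{needle}, the chains with $y'\ne y$ contribute $o(E_m)$ to $\theta_m$. Hence (\ref{plane}) and (\ref{dec}) give
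\begin{equation}\label{loc}
\theta_m(\xi)/E_m=\widetilde w(\xi)+\alpha e^{-\kappa\xi_n}\sin\kappa\xi_1+o(1),\qquad\kappa\in\{1/20,1/10\}.
\end{equation}
Here $\widetilde w(\xi)=w_y(x_{y,m}+hR_y\xi)/E_m$ is odd in $\xi_1$, and $\vert\widetilde w\vert\le C\beta+o(1)$. If $x_{y,m}$ is a site, then $\widetilde w-(-1)^m\beta\Gamma$ is harmonic in $B(0,1)$. Otherwise $\beta=o(1)$. In particular, for some $C_1$,
\begin{equation}\label{up}
\sup_{\vert\xi\vert=1/4}\vert\theta_m\vert\le C_1E_m,\qquad\int_{\vert\xi\vert=1/4}\vert\nabla\theta_m\vert dS\le C_1E_m.
\end{equation}

Let $B_*=B(e_2/2,1/8)$. We claim that there is $c_1>0$ such that, for all large $j_0$,
\begin{equation}\label{low}
\int_{B_*\cap\{\theta_m=\lambda\}}\vert\nabla\theta_m\vert dS\ge c_1E_m\quad\mbox{for almost all }\lambda\in[-c_1E_m,c_1E_m].
\end{equation}
Fix $\zeta\in C_0^\infty(B_*)$ with $0\le\zeta\le1$ and $\zeta(e_2/2)>0$. For regular values $\lambda$, the left side of (\ref{low}) is at least $\int(\theta_m-\lambda)_+\Delta\zeta\,d\xi\ge0$.

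Suppose that the claim is false. Then along a sequence with $j_0\to\infty$, the numbers $\alpha,\beta$ converge, and $\theta_m/E_m$ converges in $\{1/8<\vert\xi\vert<3/4\}$ to a harmonic function $\theta_*$. This function is odd in $\xi_1$ and satisfies $\int(\theta_*)_+\Delta\zeta\,d\xi=0$. So the subharmonic function $(\theta_*)_+$ is harmonic near $e_2/2$, where it vanishes. By the minimum principle it vanishes near that point. Oddness and analyticity give $\theta_*\equiv0$.

On the other hand, by (\ref{loc}), $\theta_*$ is the sum of $\pm(\lim\beta)\Gamma$ and a function harmonic in $B(0,3/4)$. Hence $\lim\beta=0$. Then $\lim\alpha=1$ and $\theta_*=e^{-\kappa\xi_n}\sin\kappa\xi_1$, a contradiction. This proves (\ref{low}).

{\bf Step 3: removal of the singularities.} By (\ref{E}), $E_{m-m_0}\ge e^{m_0/60}E_m$. Fix an integer $m_0$ with $c_1e^{m_0/60}\ge C_1$. Join $\overline{B(0,1/4)}$ to $\overline{B_*}-m_0e_n$ by an arc. Since $n\ge3$, we may choose it so that its projection to $\R^n/\mathbb Ze_n$ is simple and meets the projected balls only at its end points. A thin neighborhood of the two balls and the arc is a smooth domain $D$ with connected boundary. For small $\ve$, the translates $D^{3\ve}+me_n$, $m\in\mathbb Z$, are pairwise disjoint.

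Let $x_{y,m}$ be a site. The only singularity of $\theta_m$ in $D^{3\ve}$ is at the origin. For nondecreasing $\Phi$,
$$
\int_{\partial D}\Phi(\theta_m)\partial_\nu\theta_m\,dS=\int_{D\setminus B(0,1/4)}\Phi'(\theta_m)\vert\nabla\theta_m\vert^2d\xi+\int_{\vert\xi\vert=1/4}\Phi(\theta_m)\partial_r\theta_m\,dS.
$$
Put $T=C_1E_m(\Phi(C_1E_m)-\Phi(-C_1E_m))$. By (\ref{up}) and the vanishing of the flux, the last integral is at least $-T$. By the coarea formula and (\ref{low}) for the index $m-m_0$, the volume integral is at least $T$. Thus $\theta_m$ is passive on $\partial D$.

By (\ref{loc}), the functions $\theta_m/E_m$ are uniformly bounded in the connected set $D^{3\ve}\setminus\overline{B(0,1/8)}$. By (\ref{low}), their oscillation on $B_*-m_0e_n$ is at least $2C_1$. So their closure is a family $\mathcal F$ as in Proposition \ref{real}. We now fix a large $j_0$.

The cells $x_{y,m}+hR_yD^{2\ve}$, taken over all sites of all levels, are pairwise disjoint. In each cell we insert the rescaled conductivity and solution from Proposition \ref{real}, the latter multiplied by $E_m$. Since $\partial D$ is connected, we can add a constant to this solution so that it equals $\theta$ near the boundary of the cell. Outside the cells we put $\gamma^*=1$, and $u^*=\theta$ for $t<t_\infty$. Then $\gamma^*$ is a conductivity and $u^*$ is a solution in $\{0<t<t_\infty\}$. There are at most $Cj^{8n}k_j$ cells of level $j$, so for $p<2\le n-1$,
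$$
\int\vert\nabla\gamma^*\vert^pdx\le C\sum_jj^{8n}k_j^{1+p-n}<\infty.
$$

For $j>j_0$ we have $E\le A_{j-1}$ in $Z_j$. Use (\ref{w2}), (\ref{dec}) and interior estimates outside the cells, and the energy estimate inside them. This gives $\Vert u^*\Vert_{H^1(Z_j)}\le k_j^CA_{j-2}$ for $j\ge j_0+2$. By (\ref{Aj}), the right side decays faster than any power of $k_j$.

Put $u^*=0$ for $t\ge t_\infty$. Let $\chi_j(t)$ equal $1$ for $t\le t_j$ and $0$ for $t\ge t_j+\ell_j$, with $\vert\chi_j'\vert\le Cj^2$. Then $\chi_ju^*\to u^*$ in $H^1_{loc}(\{t>0\})$. Passing to the limit in $\int\gamma^*\nabla u^*\cdot\nabla(\chi_j\varphi)dx=0$, we see that $u^*$ is a solution in all of $\{t>0\}$.

Finally, $u^*=\theta$ for $t<3/4$. The function $\theta$ is not constant, by (\ref{low}), and it is analytic on a connected set. So $u^*$ is not constant near $\Sigma_{1/2}$. $\blacksquare$

\medskip
We recall two classical facts about conductivities in $\R^n$. Solutions are locally H\"older continuous \cite[Theorem 8.22]{GT}. The Green function is positive and is bounded by $C\vert x-y\vert^{2-n}$ \cite{LSW}. We also note that a compactly supported positive measure with bounded Newtonian potential belongs to $H^{-1}(\R^n)$.

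Let $Q=\prod_{i=1}^n[-2^{i/n},2^{i/n}]$. Bisecting its longest side gives two boxes congruent to $2^{-1/n}Q$. Fix $r_0$ with
$$
2^{-1/(n-2)}<r_0<2^{-1/n}.
$$
Then the interior of $Q$ contains two disjoint closed boxes $T_1,T_2$ congruent to $r_0Q$. After dilating the whole configuration, we can choose $M$ as above so that $T_1\cup T_2$ lies in its interior and $\{t\le2\}$ lies in the interior of $Q$.

\begin{proposition}\label{block}
There are constants $K$ and $K_p$, $1\le p<2$, with the following property. For $i=1,2$, let $\gamma^i$ be a conductivity equal to $1$ outside $T_i$, and let $\mu^i$ be a probability measure on $T_i$ with bounded Newtonian potential. Then there are a conductivity $\gamma^0$, equal to $1$ near $T_1\cup T_2$ and outside $Q$, and a function $w\in H^1(\R^n)$ supported in $Q$, such that
$$
-\dv(\gamma^0\gamma^1\gamma^2\nabla w)=\mu^1-\mu^2,\qquad K^{-1}\le\gamma^0\le K,\qquad\Vert\gamma^0-1\Vert_{W^{1,p}}\le K_p.
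$$
\end{proposition}

{\bf Proof.} Fix disjoint smooth convex compact neighborhoods $B_i\subset M$ of $T_i$, and let $D=\{t<1/2\}\setminus(B_1\cup B_2)$. Let $U_i$ be the decaying solution of $-\dv(\gamma^i\nabla U_i)=\mu^i$ in $\R^n$. Outside $T_i$ it is a positive harmonic function which tends to zero at infinity and carries unit flux. By Harnack's inequality, the set of all such harmonic functions is compact. This set does not depend on $\gamma^i$ or $\mu^i$.

Normalize $u^*$ from Proposition \ref{shield} so that $\vert u^*\vert\le1$ on $\Sigma_{1/2}$ and $\int_{\Sigma_{1/2}}\vert\partial_\nu u^*\vert dS\le1$. Its flux through $\Sigma_{1/2}$ is zero, because it vanishes for $t\ge2$. Define
$$
\theta=1+U_1\mbox{ near }\partial B_1,\qquad\theta=-1-U_2\mbox{ near }\partial B_2,\qquad\theta=u^*\mbox{ near }\Sigma_{1/2}.
$$
Green's formula in $\R^n\setminus B_i$ shows that $\partial B_1$ and $\partial B_2$ contribute at least $\Phi(1)$ and $-\Phi(-1)$ to the integral in (\ref{pass}). The surface $\Sigma_{1/2}$ contributes at least $\Phi(-1)-\Phi(1)$. So $\theta$ is passive.

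We apply Proposition \ref{real} to the fixed compact family of all such $\theta$. We take $\ve$ so small that $D^{3\ve}$ misses $T_1\cup T_2$ and lies in $\{t<3/4\}$. Let $\gamma^0$ be the product of $\gamma^*$ and the resulting conductivity, extended by $1$.

Add a constant to the resulting solution so that it equals $u^*$ near the outer boundary of $D^{2\ve}$. Near the two inner boundaries it equals $U_1$ and $-U_2$ up to additive constants. Continuing it by these three functions, we obtain $w$. $\blacksquare$

\medskip
{\bf Proof of Theorem \ref{main}.} Define $r(l)$, $l\ge0$, by
$$
r(l)^{n-2}=2^{-l}(1+l/l_0)^2,
$$
where $l_0$ is so large that $r(l+1)/r(l)\le r_0$ for all $l$. Then
\begin{equation}\label{two}
\sum_l2^{-l}r(l)^{2-n}<\infty,\qquad\sum_l2^lr(l)^{n-p}<\infty\quad\mbox{for all }p<2.
\end{equation}

For words $\sigma\in\{1,2\}^l$ we define boxes $Q_\sigma$ congruent to $r(l)Q$, starting from $Q_\emptyset=Q$. Given $Q_\sigma$, fix a similarity which maps $Q$ onto it, and place $Q_{\sigma i}$ inside the image of $T_i$. Let $S=\bigcap_l\bigcup_{\vert\sigma\vert=l}Q_\sigma$. Let $\mu_\sigma$ be the probability measures on $S\cap Q_\sigma$ with $\mu_\sigma=(\mu_{\sigma1}+\mu_{\sigma2})/2$.

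The boxes $Q_{\sigma1}$ and $Q_{\sigma2}$ are at distance at least $cr(\vert\sigma\vert)$. So the first series in (\ref{two}) bounds the Newtonian potential of $\mu_\emptyset$ on $S$. For any $x$ and a nearest point $x'\in S$, we have $\vert x'-y\vert\le2\vert x-y\vert$ for $y\in S$. Hence every $\mu_\sigma$ has bounded potential in $\R^n$.

Fix an integer $q$. Start with the conductivity $1$ in the boxes of generation $q$. Apply the rescaled Proposition \ref{block}, with the measures $\mu_{\sigma1},\mu_{\sigma2}$, successively in the boxes $Q_\sigma$ of generations $q-1,\dots,0$. Each application leaves the conductivity unchanged in the two smaller boxes and outside $Q_\sigma$. We obtain a conductivity $\gamma^{(q)}$ with $K^{-1}\le\gamma^{(q)}\le K$ and
$$
\int\vert\nabla\gamma^{(q)}\vert^pdx\le K_p^p\sum_l2^lr(l)^{n-p}.
$$
For $\vert\sigma\vert<q$ we also obtain $w_\sigma^{(q)}\in H^1(\R^n)$, supported in $Q_\sigma$, with $-\dv(\gamma^{(q)}\nabla w_\sigma^{(q)})=\mu_{\sigma1}-\mu_{\sigma2}$. For each $\sigma$ these functions are bounded in $H^1$, by the energy estimate.

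By (\ref{two}) and Rellich's theorem, along a subsequence $\gamma^{(q)}\to\gamma$ almost everywhere, and $w_\sigma^{(q)}\to w_\sigma$ weakly in $H^1$ for every $\sigma$. The limit $\gamma$ is a conductivity, equals $1$ outside $Q$, and satisfies $\gamma-1\in W^{1,p}(\R^n)$ for all $p<2$. Moreover,
\begin{equation}\label{ws}
-\dv(\gamma\nabla w_\sigma)=\mu_{\sigma1}-\mu_{\sigma2},\qquad\operatorname{supp}w_\sigma\subset Q_\sigma.
\end{equation}
After a similarity we may assume that $Q\subset\Omega$.

Let $u\in H^1(\Omega)$ be any solution of (\ref{eq}). It is continuous in $\Omega$. Testing (\ref{eq}) with $w_\sigma$ and using (\ref{ws}), we get $\int u\,d\mu_{\sigma1}=\int u\,d\mu_{\sigma2}$. Hence all the means $\int u\,d\mu_\sigma$ are equal to one number $c_u$. Since the boxes shrink to points,
\begin{equation}\label{const}
u=c_u\quad\mbox{on }S.
\end{equation}

The function $w_\emptyset$ is not zero, and it is bounded by the estimate for the Green function. Choose $\lambda>0$ with $\lambda\Vert w_\emptyset\Vert_{L^\infty}\le1/2$, and set
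$$
\rho=1+\lambda w_\emptyset,\qquad\gamma_1=\gamma,\qquad\gamma_2=\rho^2\gamma.
$$
Since $\rho\in H^1(\Omega)\cap L^\infty(\Omega)$, both conductivities lie in $W^{1,p}(\Omega)$ for all $p<2$. They are different, and they equal $1$ outside $Q$.

For $u$ as above, put $\widetilde u=c_u+(u-c_u)/\rho$. This function belongs to $H^1(\Omega)$ and equals $u$ outside $Q$. For $\varphi\in C_0^\infty(\Omega)$,
\begin{align*}
\int_\Omega\gamma_2\nabla\widetilde u\cdot\nabla\varphi\,dx
&=\int_\Omega\gamma\nabla u\cdot\nabla(\rho\varphi)\,dx-\int_\Omega\gamma\nabla\rho\cdot\nabla\big((u-c_u)\varphi\big)\,dx\\
&=-\lambda\int(u-c_u)\varphi\,d(\mu_1-\mu_2)=0,
\end{align*}
by (\ref{ws}) and (\ref{const}). Thus $\widetilde u$ solves the equation with conductivity $\gamma_2$ and has the same Cauchy data as $u$. Since the Dirichlet problem is uniquely solvable for both conductivities, $\mathcal C_{\gamma_1}=\mathcal C_{\gamma_2}$. $\square$

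\end{document}
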